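# Gaussian Equivalence of Multivariate Dynamic Models Based on a Dynamic Rosenblatt Transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper considers the asymptotic equivalence, in the sense of Le Cam, of nonparametric multivariate models and Gaussian white noise. The data form a Markov process of order $p\ge0$ in dimension $d$, whose transition density is bounded away from zero and has Hölder smoothness $s$. It is shown that equivalence holds if and only if $s>(p+1)d/2$, and a polynomial rate for the Le Cam distance is given. For $p=0$ this extends Nussbaum's theorem on density estimation to every dimension at the sharp threshold. The proof uses the dynamic Rosenblatt transform to turn the sample into a Brownian motion with drift, and then reweights the path sequentially so that its information matrix is exactly nonrandom. The method is also applied to nonparametric autoregression.

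**Keywords:** Le Cam distance, white noise model, multivariate density, transition density, Rosenblatt transform.

**JEL classification:** C12, C14, C32.

## 1 Introduction

Optimal nonparametric procedures are usually derived in the Gaussian white noise model, where exact calculations are possible. Economic and financial data, however, are multivariate, non-Gaussian and serially dependent. Asymptotic equivalence (Le Cam 1986) connects the two settings. If two models are equivalent, every test, estimator or confidence set in one has a counterpart in the other with the same limiting risk, for all bounded losses at once. It is therefore important to know which multivariate models are equivalent to white noise, and how much smoothness this takes.

The univariate theory is well developed. Brown and Low (1996) treated Gaussian regression and Nussbaum (1996) treated i.i.d. sampling from a density, both for smoothness above $1/2$. Brown and Zhang (1998) showed that this threshold cannot be lowered. Brown et al. (2004) made the equivalence for densities constructive, and Ray and Schmidt-Hieber (2018) found its rate. In dimension $d$, Reiß (2008) obtained the threshold $d/2$ for regression with Gaussian errors. For dependent data there are results on Gaussian time series (Golubev et al. 2010), scalar autoregression (Grama and Neumann 2006) and diffusions (Delattre and Hoffmann 2002, Dalalyan and Reiß 2006, 2007). To our knowledge, Nussbaum's theorem at the threshold $d/2$ has remained open for every $d\ge2$, and so has the corresponding problem for a transition density, even that of a scalar first-order chain.

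In this paper we solve both problems. We start from the idea that Kheifets (2018), following Rosenblatt (1952) and Diebold et al. (1999), uses for specification testing. Stack the coordinates of a multivariate series and apply to each its distribution function conditional on all earlier ones. Under the reference model, the result is i.i.d. uniform whatever the cross-sectional and time dependence. We use this fact to represent the sample as one Brownian path. Under a neighboring model the path acquires a drift that is nearly linear in the parameter. Dimension, non-normality and dynamics then appear in a single object, a random information matrix, and we remove its randomness by a feedback rule.

Our contribution has three parts. We bound the Le Cam distance for a general dynamic model in terms of its conditional scores. We deduce local and global equivalence for densities and transition densities above half the dimension, and local equivalence for autoregression. Finally, we show that for densities and transition densities equivalence fails at and below that threshold.

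Section 2 states the main results and describes the construction. Section 3 gives applications, and Section 4 concludes. All proofs are in the Appendix.

## 2 The Gaussian Approximation

### 2.1 Our proposal

Suppose that we observe $Y_1,\dots,Y_n\in[0,1]^d$. Fix $p\ge0$ and put
$$X_t=(Y_{t-1},\dots,Y_{t-p}),\qquad Z_t=(X_t,Y_t)\in[0,1]^k,\qquad k=(p+1)d.$$
The initial state $X_1$ is arbitrary and known. Given the past, $Y_t$ has density $f(y|X_t)$. For $p=0$ the sample is i.i.d.

The $C^s$ norm of a function is the largest of the sup norms of its derivatives of order at most $\lceil s\rceil-1$ and the Hölder constants, with exponent $s-\lceil s\rceil+1$, of the highest ones. Fix $0<c<1<L$. The parameter space $\mathcal F$ consists of all transition densities with $f\ge c$ and $\|f\|_{C^s}\le L$. We call this experiment $\mathcal E_n$. Let $\pi_f$ be the stationary density of $X_t$, with $\pi_f=1$ if $p=0$. It lies between $c^p$ and $L^p$.

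For two experiments $(P_f)$ and $(Q_f)$ with the same parameter set, the deficiency is $\inf_K\sup_f\mathrm{TV}(KP_f,Q_f)$. Here $K$ ranges over Markov kernels and $\mathrm{TV}(P,Q)=\sup_A|P(A)-Q(A)|$. The Le Cam distance $\Delta$ is the larger of the two deficiencies. It satisfies the triangle inequality and is unchanged by passing to a sufficient statistic.

For a known weight $w(x)\ge0$, let $\mathcal G(w)$ be the experiment of observing
$$dR(z)=2\sqrt{w(x)f(y|x)}\,dz+dW(z),\qquad z=(x,y)\in[0,1]^k,$$
where $W$ is Gaussian white noise. By sufficiency, independent observations from $\mathcal G(w)$ and $\mathcal G(w')$ are together equivalent to $\mathcal G(w+w')$. Define
$$\gamma_n=C_0\Big(\frac{\log^2n}{n}\Big)^{s/(2s+k)},\qquad r_n=n^{-(2s-k)/(4s+2k)}(\log n)^6,$$
and $\mathcal F_n(f_0)=\{f\in\mathcal F:\|f-f_0\|_\infty\le\gamma_n\}$. For $C_0$ large enough, these neighborhoods can be located from the data.

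The natural weight $n\pi_f$ is unknown when $p\ge1$, so the global Gaussian experiment $\mathcal G_n$ has two stages.

* First observe $\mathcal G(w_1)$ with $w_1=c^pn/4$, and compute an estimator $\hat f$.
* Then observe $\mathcal G(n\pi_{\hat f}-w_1)$ with independent noise.

The estimator takes finitely many values in $\mathcal F$ and satisfies $\sup_fP_f(\|\hat f-f\|_\infty>\gamma_n)\le C/n$. Any such estimator may be used, and one is constructed in A.4. For $p=0$ the weights do not involve $\hat f$, and $\mathcal G_n$ is equivalent to $\mathcal G(n)$.

**Theorem 1.** *Let $s>k/2$, and fix $C_0$ large enough. There is a constant $C$, independent of $n$, $f_0$ and the initial state, such that for all large $n$:*

*(a) for every $f_0\in\mathcal F$, $\Delta(\mathcal E_n,\mathcal G(n\pi_{f_0}))\le Cr_n$ on the parameter set $\mathcal F_n(f_0)$;*

*(b) $\Delta(\mathcal E_n,\mathcal G_n)\le Cr_n$ on the whole of $\mathcal F$.*

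*In particular, for every $d$ and $s>d/2$, an i.i.d. sample from a density $f\in\mathcal F$ on $[0,1]^d$ is asymptotically equivalent to observing $2\sqrt{f(y)}\,dy+n^{-1/2}dW(y)$.*

**Theorem 2.** *Let $0<s\le k/2$. Then $\liminf_n\Delta(\mathcal E_n,\mathcal G_n)>0$ on $\mathcal F$, whichever $\mathcal F$-valued estimator defines the second stage.*

We now describe how data are turned into a Gaussian observation near $f_0$. Approximate $f/f_0-1$ by $\theta'\psi$, where $\psi$ is a known vector of conditionally centered scores. Let $\Sigma$ be their stationary covariance matrix.

1. Apply the dynamic Rosenblatt transform of $f_0$, and then the normal quantile function. Under $f_0$ this gives i.i.d. standard normal vectors.
2. Join their partial sums by independent Brownian bridges, obtaining a path $B$.
3. Write $\psi(Z_t)=\int_{t-1}^tA_\tau'\,dB_\tau$. Under $f$, the drift of $B$ is close to $A_\tau\theta$.
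4. Divide the sample into batches of sizes about $n/2,n/4,\dots$. In each batch, replace $A$ by a reweighted design $\tilde A$ that corrects the excess or shortage of information in the earlier batches.
5. Fill the small remainder with artificial noise, so that $\int\tilde A'\tilde A\,d\tau$ equals a fixed matrix $S_0$ on every path. Report $\Xi=\int\tilde A'dB$.

The matrix $S_0$ is a slight regularization of $n\Sigma$. If the drift were $\tilde A\theta$, then $\Xi$ would be sufficient and exactly $N(S_0\theta,S_0)$. So it is enough to show that $\tilde A\theta$ is close to the true drift, and this bounds both deficiencies at once.

### 2.2 Comparison with Nussbaum (1996) and related results

The Hungarian construction used by Nussbaum (1996), the quantile couplings of Brown et al. (2004) and the multinomial approximation of Carter (2002) all work with step functions. Step functions gain nothing from smoothness above one, while $s>d/2$ requires $s>1$ as soon as $d\ge2$. Cattaneo and Yu (2024) point to the same obstacle in strong approximation. Our construction accepts any bounded scores, so it can use piecewise polynomials of any degree. For $k=1$ and $1/2<s\le1$, the power of $n$ in $r_n$ is the one that Ray and Schmidt-Hieber (2018) show to be optimal.

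Recent Gaussian couplings, such as those of Cattaneo et al. (2026), Fang et al. (2026) and Ruan (2026), approximate a sum under one probability law. Equivalence requires a single randomization that is accurate in total variation under every $f$. Even on $\mathcal F_n(f_0)$ these laws are not contiguous. We therefore make all estimates under the true $f$, while the construction uses only $f_0$.

Several ingredients have predecessors. Eldan et al. (2020) prove central limit theorems by embedding summands in Brownian motion and comparing square roots of random covariance matrices. Lai and Siegmund (1983) obtain normality by fixing the observed information, and time changes play this role for scalar diffusions in Delattre and Hoffmann (2002) and Dalalyan and Reiß (2006). Predictable weights that stabilize the variance are used for adaptively collected data by Deshpande et al. (2018) and Hadad et al. (2021). Reiß (2008) rescales a random design after observing it, which is possible because his design is independent of the errors. Ours is not, and step 4 takes the place of that rescaling.

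The role of step 4 is easiest to see for a scalar parameter. Suppose the information falls short of its target by a fraction $\varepsilon$. Filling the gap with noise costs $\varepsilon$ times the squared signal. Reweighting later observations costs only $\varepsilon^2$ times the squared signal. The matrix version of this second-order bound gives the threshold $k/2$.

## 3 Applications

Consider specification testing first. Let $\mathcal F_0\subset\mathcal F$ be any null hypothesis, for example a parametric family of conditional distributions. By Theorem 1, every test in $\mathcal E_n$ has a counterpart in $\mathcal G_n$ whose rejection probability differs by $O(r_n)$ uniformly over $\mathcal F$, and conversely. Size and power against smooth alternatives can therefore be studied in Gaussian noise. A scalar first-order model needs $s>1$, and a bivariate first-order model needs $s>2$.

The method also covers models with more structure. Let $p\ge1$ and consider the scalar autoregression
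$$Y_t=m_0(X_t)+g(X_t)+e_t .$$
The function $m_0$ is known, bounded and Borel on $\mathbb R^p$. The errors are i.i.d. with a known positive density $\nu$, and $\log\nu$ has bounded continuous first and second derivatives. Student and logistic errors qualify, but normal errors do not. Let $I_\nu=\int\nu'^2/\nu$, and let $\pi_0$ be the stationary density of $X_t$ when $g=0$. Compute $\gamma_n$ and $r_n$ with $k=p$.

**Theorem 3.** *Let $s>p/2$. Let $g$ range over the functions that vanish outside $[0,1]^p$ and satisfy $\|g\|_{C^s}\le L$ and $\|g\|_\infty\le\gamma_n$ on that cube. Then the autoregression is within Le Cam distance $Cr_n$ of observing*
$$\sqrt{nI_\nu\pi_0(x)}\,g(x)\,dx+dW(x),\qquad x\in[0,1]^p .$$

For $p=1$ the requirement is $s>1/2$. The local result of Grama and Neumann (2006), for a different class of error densities, requires $s>5/2$.

## 4 Conclusion

We have shown that multivariate densities and transition densities are asymptotically equivalent to Gaussian noise exactly when their smoothness exceeds half the number of arguments. The dynamic Rosenblatt transform reduces the problem to a Brownian motion with an adaptive design, and a feedback rule makes the information in that design nonrandom. We have not shown that the rate $r_n$ is optimal for $k\ge2$, and we have not treated densities that approach zero.

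## A Appendix

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm. For symmetric matrices, $A\preceq B$ means that $B-A$ is positive semidefinite. The constant $C$ may change from line to line. It is absolute in A.1 and A.2, and later depends only on the fixed constants of the model.

### A.1 Asymptotic properties

We begin with a general dynamic model, which need not be Markov or stationary. Let $\mathcal P$ be a family of laws of $(Y_1,\dots,Y_n)$, with $Y_t\in\mathbb R^d$ and $n\ge3$. Let $P_0$ be a reference law and $\Omega_t=(Y_1,\dots,Y_{t-1})$. The conditions below hold for every history.

**Assumption 1.** Under $P_0$, $Y_t$ has a Lebesgue density given $\Omega_t$. Under $P\in\mathcal P$, this density is multiplied by $1+h_t(\Omega_t,Y_t)$, where $|h_t|\le\eta\le1/2$.

**Assumption 2.** There are functions $\psi_t(\Omega_t,Y_t)\in\mathbb R^D$, not depending on $P$, with $|\psi_t|\le\beta$ and $\mathrm E_0(\psi_t|\Omega_t)=0$. For each $P\in\mathcal P$ there is $\theta=\theta(P)$ with $|h_t-\theta'\psi_t|\le\eta^2$ for all $t$.

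**Assumption 3.** Put $V_t=\mathrm E_0(\psi_t\psi_t'|\Omega_t)$. There are a matrix $0\preceq\Sigma\preceq\beta^2I$ and an integer $1\le q\le n$ such that, for all $P\in\mathcal P$ and $t>q$,
$$(1-\eta)\Sigma\preceq\mathrm E_P(V_t\,|\,Y_1,\dots,Y_{t-q})\preceq(1+\eta)\Sigma .$$

**Proposition 4.** *Suppose Assumptions 1–3 hold. Put $\ell=\log(nD)$ and $\lambda=C_1(q\beta^2\ell^2+n\eta^2\|\Sigma\|)$, where $C_1\ge1$ is a large absolute constant. The Le Cam distance between $\mathcal P$ and $\{N(n\Sigma\theta(P),n\Sigma):P\in\mathcal P\}$ is at most*
$$C\Big(n^{-1/2}+\sqrt n\,\eta^2+\ell^{5/2}\sqrt\lambda\,\sup_P|\theta(P)|\Big).$$

The proof, given in A.2, uses three auxiliary results. The first and the third are of a standard type.

**Proposition 5.** *Let $G_1,\dots,G_m$ be adapted $D\times D$ matrices with $0\preceq G_i\preceq\kappa I$, and let $\bar G_i$ be the conditional mean of $G_i$ given the preceding $\sigma$-field. For $0<\varepsilon\le1$ and $u>0$, with probability at least $1-2De^{-u}$,*
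$$\pm\sum_i(G_i-\bar G_i)\preceq\varepsilon\sum_i\bar G_i+\frac{\kappa u}{\varepsilon}I .$$

*Proof.* We use the following consequence of Lieb's theorem (Tropp 2012, Corollary 3.3). For a fixed symmetric matrix $H$ and a bounded random symmetric matrix $X$,
$$\mathrm E\operatorname{tr}\exp(H+X)\le\operatorname{tr}\exp(H+\log\mathrm Ee^X).$$
Let $a=\pm\varepsilon/\kappa$. Since $e^x\le1+x+x^2$ on $[-1,1]$, we have $e^{aG_i}\preceq I+(a+a^2\kappa)G_i$. The logarithm is operator monotone, so the logarithm of the conditional mean of $e^{aG_i}$ is at most $(a+a^2\kappa)\bar G_i$. Hence
$$\operatorname{tr}\exp\sum_{i\le j}\big[aG_i-(a+a^2\kappa)\bar G_i\big]$$
is a supermartingale starting at $D$. By Markov's inequality, the largest eigenvalue of the final sum exceeds $u$ with probability at most $De^{-u}$. Divide by $|a|$. ∎

**Proposition 6.** *Let $M,S\succeq0$, $\|S\|\le\Lambda$ and $\Lambda\ge4\lambda>0$. If $\pm(M-S)\preceq\varepsilon S+(\lambda/\varepsilon)I$ for all $0<\varepsilon\le1$, then*
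$$\|M^{1/2}-S^{1/2}\|\le\sqrt\lambda\,\big(3+\log(\Lambda/\lambda)\big).$$

*Proof.* We have
$$M^{1/2}-S^{1/2}=\frac1\pi\int_0^\infty t^{1/2}D_t\,dt,\qquad D_t=(S+tI)^{-1}-(M+tI)^{-1}.$$
For $t<4\lambda$, use $\|D_t\|\le1/t$.

For $4\lambda\le t\le\Lambda$, take $\varepsilon=\sqrt{\lambda/t}\le1/2$. Then $M+tI$ lies between $(1-\varepsilon)(S+tI)$ and $(1+\varepsilon)(S+tI)$. Inverting gives $\|D_t\|\le2\varepsilon/t$.

For $t>\Lambda$, take $\varepsilon=\sqrt{\lambda/\Lambda}$ to get $\|D_t\|\le\|M-S\|/t^2\le2\sqrt{\lambda\Lambda}/t^2$.

The three parts of the integral are at most $4\sqrt\lambda$, $2\sqrt\lambda\log(\Lambda/4\lambda)$ and $4\sqrt\lambda$. ∎

**Proposition 7.** *Let $W$ be a Brownian motion under $P$, and let $\delta$ be predictable. Suppose $Q$ is a probability measure with $dQ/dP=\exp(\int\delta'dW-\frac12\int|\delta|^2)$. Then $\mathrm{TV}(P,Q)\le3\sqrt v$, where $v=\mathrm E_P\min(1,\int|\delta|^2)$.*

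*Proof.* We have $\mathrm{TV}(P,Q)=\mathrm E_P(1-dQ/dP)_+\le\mathrm E_P\min(1,|\log(dQ/dP)|)$. Stop when $\int|\delta|^2$ reaches one, which happens with probability at most $v$. The stopped stochastic integral has mean absolute value at most $\sqrt v$, and the stopped quadratic term has mean $v/2$. The total is at most $v+\sqrt v+v/2\le3\sqrt v$. ∎

### A.2 Rosenblatt transforms and the proof of Proposition 4

**Step 1: the Brownian path.** Let $F_{tj}$ be the $P_0$-distribution function of $Y_{tj}$ given $\Omega_t,Y_{t1},\dots,Y_{t,j-1}$. Put $\xi_{tj}=\Phi^{-1}(F_{tj}(Y_{tj}))$, where $\Phi$ is the standard normal distribution function. Under $P_0$ the $nd$ variables $\xi_{tj}$ are i.i.d. standard normal (Rosenblatt 1952; Kheifets 2018, Proposition 1). The conditional quantile functions recover $Y_1,\dots,Y_t$ from $\xi_1,\dots,\xi_t$ almost surely.

Construct a path $B$ in $\mathbb R^d$ with $B_0=0$ and $B_t-B_{t-1}=\xi_t$, using independent Brownian bridges between integer times. Continue it on $[n,n+D]$ by an independent Brownian motion. Under $P_0$, $B$ is a Brownian motion. Under $P$ its law has density $\prod_t(1+h_t)$ with respect to Wiener measure. Observing $B$ is equivalent to observing the data, so we keep the symbols $P$ and $P_0$ for its laws.

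Let $\mathcal B_\tau$ be the filtration of $B$, taken to be trivial for $\tau\le0$. For any $\mathcal B_t$-measurable positive semidefinite matrix $G$, including a nonnegative scalar,
$$(1-\eta)\mathrm E_0(G|\mathcal B_{t-1})\preceq\mathrm E_P(G|\mathcal B_{t-1})\preceq(1+\eta)\mathrm E_0(G|\mathcal B_{t-1}).\tag{1}$$

By Itô's representation theorem under $P_0$,
$$\psi_t=\int_{t-1}^tA_\tau'\,dB_\tau,\qquad h_t=\int_{t-1}^ta_\tau'\,dB_\tau,$$
with a predictable $d\times D$ matrix $A$ and a predictable vector $a$. The process $A$ does not depend on $P$. Set $A=0$ and $a=0$ after time $n$.

By Girsanov's theorem, the drift of $B$ under $P$ on $(t-1,t]$ is
$$\mu_\tau=\frac{a_\tau}{1+\mathrm E_0(h_t|\mathcal B_\tau)},$$
and $\mu_\tau=0$ after time $n$. Thus $|\mu_\tau-a_\tau|\le2\eta|a_\tau|$. By the Itô isometry, the conditional $P_0$-means of $\int_{t-1}^t|a|^2$ and $\int_{t-1}^t|a-A\theta|^2$ given $\mathcal B_{t-1}$ are at most $\eta^2$ and $\eta^4$. With (1), this gives
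$$\mathrm E_P\int|\mu_\tau-A_\tau\theta|^2d\tau\le15\,n\eta^4.\tag{2}$$

**Step 2: bounding the information in one observation.** Let $J_t=\int_{t-1}^t\operatorname{tr}(A'A)\,d\tau$. For $\tau\in[t-1,t]$, the $P_0$-mean of $\int_\tau^t\operatorname{tr}(A'A)$ given $\mathcal B_\tau$ is the trace of the conditional variance of $\psi_t$. It is therefore at most $\beta^2$.

Write $J_t^m$ as $m!$ times an integral over ordered times, and condition successively, starting from the last. This gives $\mathrm E_0(J_t^m|\mathcal B_{t-1})\le m!\beta^{2m}$, and so $\mathrm E_0(e^{J_t/(2\beta^2)}|\mathcal B_{t-1})\le2$.

Put $\kappa=4\beta^2\ell$. Since $x1\{x\ge\kappa\}\le4\beta^2e^{x/(2\beta^2)}e^{-\ell}$ for $x\ge0$,
$$\mathrm E_0(J_t1\{J_t\ge\kappa\}\,|\,\mathcal B_{t-1})\le8\beta^2/n .$$
On each interval $(t-1,t]$, let $A^c$ equal $A$ until the running integral of $\operatorname{tr}(A'A)$ reaches $\kappa$, and zero afterwards. Put $G_t=\int_{t-1}^t(A^c)'A^c\,d\tau$. Then
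$$0\preceq G_t\preceq\kappa I,\qquad V_t-\frac{8\beta^2}{n}I\preceq\mathrm E_0(G_t|\mathcal B_{t-1})\preceq V_t,\tag{3}$$
and by (1),
$$\mathrm E_P\int|(A-A^c)\theta|^2d\tau\le12\beta^2|\theta|^2.\tag{4}$$

**Step 3: the information in a batch.** Put $N_0=n$ and $N_{b+1}=\lfloor N_b/2\rfloor$. Let $b^*\le\log_2n+1$ be the first index with $N_{b^*}=0$. For $b<b^*$, batch $b$ consists of the times $n-N_b<t\le n-N_{b+1}$. Its size is $n_b=\lceil N_b/2\rceil$. Let $\Gamma_b$ be the sum of the $G_t$ in this batch.

We claim that, under each $P\in\mathcal P$ and with probability at least $1-C/n$,
$$\pm(\Gamma_b-n_b\Sigma)\preceq\varepsilon n_b\Sigma+\frac\lambda\varepsilon I\qquad\text{for all }b<b^*\text{ and }0<\varepsilon\le1.\tag{5}$$

Put $\bar G_t=\mathrm E_P(G_t|\mathcal B_{t-q})$. The bridges are independent of the data. Hence (1), (3) and Assumption 3 give
$$\pm(\bar G_t-\Sigma)\preceq3\eta\Sigma+(8\beta^2/n)I\qquad\text{for }t>q.$$
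For $t\le q$ we use $\pm(\bar G_t-\Sigma)\preceq\kappa I$. Summing over a batch,
$$\pm\Big(\sum_t\bar G_t-n_b\Sigma\Big)\preceq3\eta n_b\Sigma+3q\kappa I.$$
In particular, $\sum_t\bar G_t\preceq3n_b\Sigma+3q\kappa I$.

Split each batch into residue classes modulo $q$. Apply Proposition 5 with $u=3\ell$ to every class and every dyadic $\varepsilon\in[1/(12n),1]$. There are at most $Cn^2$ applications, so all succeed with probability at least $1-C/n$. Adding over the classes gives
$$\pm(\Gamma_b-n_b\Sigma)\preceq3(\varepsilon+\eta)n_b\Sigma+\Big(6q\kappa+\frac{3q\kappa\ell}{\varepsilon}\Big)I.$$
Since $\eta\le\varepsilon+\eta^2/\varepsilon$, the right side is at most
$$6\varepsilon n_b\Sigma+C\varepsilon^{-1}\big(q\beta^2\ell^2+n\eta^2\|\Sigma\|\big)I.$$
Given $\varepsilon'\in[1/n,1]$, choose a dyadic $\varepsilon\in(\varepsilon'/12,\varepsilon'/6]$. This proves (5) at $\varepsilon'$ if $C_1$ is large. For $\varepsilon'<1/n$, (5) follows from $\|\Gamma_b-n_b\Sigma\|\le n\kappa\le n\lambda$.

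**Step 4: the feedback rule.** Define
$$S_b=N_b\Sigma+4\lambda I .$$
Within batch $b$, let $A^\circ$ equal $A^c$ until the first time at which $S_b$ minus the running integral of $(A^c)'A^c$ over that batch becomes singular. Let $A^\circ=0$ for the rest of the batch. Let $\Gamma_b^\circ$ be the integral of $(A^\circ)'A^\circ$ over the batch. Then $\Gamma_b^\circ\preceq S_b$ on every path.

Starting from $K_0=S_0^{1/2}$, put
$$\tilde A_\tau=A_\tau^\circ S_b^{-1/2}K_b\quad\text{in batch }b,\qquad K_{b+1}=(S_b-\Gamma_b^\circ)^{1/2}S_b^{-1/2}K_b .\tag{6}$$
For $j=1,\dots,D$, on $(n+j-1,n+j]$ let the first row of $\tilde A$ be the $j$th row of $K_{b^*}$, and let its other rows be zero.

The process $\tilde A$ is predictable and does not depend on $P$. By (6), the integral of $\tilde A'\tilde A$ over batch $b$ is $K_b'K_b-K_{b+1}'K_{b+1}$. The integral over $(n,n+D]$ is $K_{b^*}'K_{b^*}$. The sum telescopes:
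$$\int_0^{n+D}\tilde A_\tau'\tilde A_\tau\,d\tau=S_0\qquad\text{on every path.}\tag{7}$$

We next show that the reweighting is small on the event (5). Note that $\Sigma\preceq\lambda I$. Taking $\varepsilon=1/2$ in (5) gives
$$\Gamma_b\preceq(N_b+1)\Sigma+2\lambda I\preceq S_b-\lambda I.$$
So no stopping occurs, $A^\circ=A^c$ and $\Gamma_b^\circ=\Gamma_b$.

Moreover, $(S_b-\Gamma_b)-S_{b+1}=n_b\Sigma-\Gamma_b$. Since $n_b\le N_{b+1}+1$, we also have $n_b\Sigma\preceq S_{b+1}$. Proposition 6, with $\Lambda=(n+4)\lambda$, now yields
$$\|(S_b-\Gamma_b)^{1/2}-S_{b+1}^{1/2}\|\le C\ell\sqrt\lambda .$$
Let $H_b=K_b-S_b^{1/2}$, so that $H_0=0$. By (6),
$$H_{b+1}=\big[(S_b-\Gamma_b)^{1/2}-S_{b+1}^{1/2}\big]+(S_b-\Gamma_b)^{1/2}S_b^{-1/2}H_b .$$
The matrix multiplying $H_b$ has norm at most one. Therefore $\|H_b\|\le C\ell^2\sqrt\lambda$ for all $b\le b^*$.

In batch $b$ we have $(\tilde A-A^c)\theta=A^cS_b^{-1/2}H_b\theta$. Because $\Gamma_b\preceq S_b$, its integrated square is at most $|H_b\theta|^2$. After time $n$ the integrated square is $|K_{b^*}\theta|^2$, where $K_{b^*}=2\sqrt\lambda I+H_{b^*}$. Thus, on the event (5),
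$$\int_0^{n+D}|(\tilde A-A^c)\theta|^2d\tau\le C\ell^5\lambda|\theta|^2.\tag{8}$$

**Step 5: the Gaussian experiment.** Put $\Xi=\int\tilde A'dB$. By (7) and Novikov's criterion,
$$\frac{dQ_\theta}{dP_0}=\exp\big(\theta'\Xi-\tfrac12\theta'S_0\theta\big)$$
defines a probability measure for every $\theta\in\mathbb R^D$. Since these densities integrate to one, $\Xi\sim N(0,S_0)$ under $P_0$. Consequently $\Xi\sim N(S_0\theta,S_0)$ under $Q_\theta$, and $\Xi$ is sufficient for $(Q_\theta)$.

Apply Proposition 7 to $P$ and $Q_{\theta(P)}$, with $W=B-\int\mu\,d\tau$ and $\delta=\tilde A\theta-\mu$. By (2), (4), (5) and (8),
$$\mathrm{TV}(P,Q_{\theta(P)})\le C\big(n^{-1}+n\eta^4+\ell^5\lambda|\theta|^2\big)^{1/2}.$$
The two families live on the same sample space, so this bounds both deficiencies.

Finally, $N(S_0\theta,S_0)$ is equivalent to observing $N(n\Sigma\theta,n\Sigma)$ together with an independent $N(2\sqrt\lambda\theta,I)$. The latter is within $\sqrt\lambda|\theta|$ of $N(0,I)$ in total variation. This proves Proposition 4. ∎

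### A.3 Verifying assumptions

Throughout A.3 and A.4, $s>k/2$, $n$ is large and $\gamma=\gamma_n$.

**Stationary densities.** For $p\ge1$, the $p$-step transition density $f^{(p)}$ of $X_t$ is a product of $p$ factors $f$. It lies in $[c^p,L^p]$, so $p$ steps contract $L^1$ distances between probability densities by the factor $1-c^p$. A further $p$ steps turn an $L^1$ bound into a uniform bound, at the cost of a factor $L^p$. Also $\|f^{(p)}-f_0^{(p)}\|_\infty\le C\|f-f_0\|_\infty$. It follows that $\pi_f$ exists, is unique, and satisfies
$$c^p\le\pi_f\le L^p,\qquad\|\pi_f-\pi_{f_0}\|_\infty\le C\|f-f_0\|_\infty .\tag{9}$$
It also follows that, for $q=\lceil C\log n\rceil$ and $t\ge q$, the density of $X_t$ given $Y_1,\dots,Y_{t-q}$ is uniformly within $n^{-2}$ of $\pi_f$. The identity $\pi_f=\int\pi_f(x)f^{(p)}(\cdot|x)\,dx$ shows that $\|\pi_f\|_{C^s}\le C$. For $p=0$ these facts are trivial.

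**Scores.** Choose integers $j_0\le j_1$ with $2^{-j_0s}\asymp\gamma$ and $2^{j_1k}\asymp n$. For each level $j_0\le j\le j_1$ and each dyadic cube of side $2^{-j}$ in $[0,1]^k$, take the monomials of degree less than $s$ in coordinates rescaled to the unit cube. Extend them by zero outside their cube, and collect all these functions in a vector $\phi(z)\in\mathbb R^D$. Then
$$D\le Cn,\qquad|\phi|^2\le C\log n,\qquad\Big\|\int\phi\phi'dz\Big\|\le C\gamma^{k/s}.\tag{10}$$
For the last bound, split a unit vector $v$ into its levels $v_j$. Then $\|v'\phi\|_2\le C\sum_j2^{-jk/2}|v_j|\le C2^{-j_0k/2}$.

Suppose $\|g\|_{C^s}\le2L$ and $\|g\|_\infty\le\gamma$. Let $g_j$ be the piecewise Taylor polynomial of $g$ at level $j$, so that $\|g-g_j\|_\infty\le C2^{-js}$. Write
$$g_{j_1}=g_{j_0}+\sum_{j_0<j\le j_1}(g_j-g_{j-1})=\theta'\phi .$$
The term at level $j$ is bounded by $C2^{-js}$. So are its coefficients, by equivalence of norms on a fixed space of polynomials. Since $s>k/2$ and $n\gamma^{2+k/s}\asymp\log^2n$,
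$$|\theta|^2\le C\sum_{j\ge j_0}2^{j(k-2s)}\le C\gamma^{2-k/s}\le\frac{Cn\gamma^4}{\log^2n},\qquad\|g-\theta'\phi\|_\infty\le Cn^{-s/k}\le C\gamma^2.\tag{11}$$

**Proof of Theorem 1(a).** Let $P_0$ be the law under $f_0$. Take $g=f-f_0$ and $h=g/f_0$, and define
$$\psi(x,y)=\frac{\phi(x,y)}{f_0(y|x)}-\int\phi(x,y')\,dy',\qquad\Sigma=\int\psi\psi'\,\pi_{f_0}f_0\,dz .$$
Put $h_t=h(Z_t)$ and $\psi_t=\psi(Z_t)$. The scores are conditionally centered under $f_0$. Since $\int g(x,y)\,dy=0$, (11) gives $|h-\theta'\psi|\le C\gamma^2$. Assumptions 1 and 2 therefore hold with $\eta=C\gamma$ and $\beta^2=C\log n$.

The matrix $V_t$ is a positive semidefinite function of $X_t$, and its mean under $\pi_{f_0}$ is $\Sigma$. Under $f$, the density of $X_t$ given $Y_1,\dots,Y_{t-q}$ lies between $(1-C\gamma)\pi_{f_0}$ and $(1+C\gamma)\pi_{f_0}$. This gives Assumption 3, after increasing the constant in $\eta$.

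A variance is at most the corresponding second moment, so (10) gives $\|\Sigma\|\le C\gamma^{k/s}$. Hence $\lambda\le C\log^4n$. By (11), the bound in Proposition 4 is at most
$$C\sqrt n\,\gamma^2(\log n)^{7/2}\le Cr_n.$$

The experiment $N(n\Sigma\theta,n\Sigma)$ is equivalent, by sufficiency, to white noise with drift $\sqrt{n\pi_{f_0}f_0}\,\theta'\psi$. Subtracting the known function $2\sqrt{n\pi_{f_0}f_0}$ from $\mathcal G(n\pi_{f_0})$ leaves the drift $2\sqrt{n\pi_{f_0}f_0}\,(\sqrt{1+h}-1)$. These two drifts differ by at most $C\sqrt n\gamma^2$. The total variation distance between two white noise laws is at most the $L^2$ distance between their drifts. This proves (a). ∎

**Proof of Theorem 3.** Use (10) and (11) with $k=p$, and set $\phi=0$ outside the cube. Put $e=Y_t-m_0(X_t)$ and $\psi_t=-\phi(X_t)(\log\nu)'(e)$. Then
$$h_t=\frac{\nu(e-g(X_t))}{\nu(e)}-1=-g(X_t)(\log\nu)'(e)+O(\gamma^2)$$
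uniformly. Assumptions 1 and 2 hold with the same orders of $\eta$ and $\beta$ as before.

Relative to $\nu(y)\,dy$, the transition density is bounded above and away from zero, and it changes by at most $C\gamma$ when $g$ is added. The argument for (9) applies to densities relative to $\nu^{\otimes p}$. It gives Assumption 3 with $\Sigma=I_\nu\int\phi\phi'\pi_0\,dx$.

The density $\pi_0$ is bounded, so $\|\Sigma\|\le C\gamma^{k/s}$ and Proposition 4 again gives $Cr_n$. The resulting Gaussian experiment is white noise with drift $\sqrt{nI_\nu\pi_0}\,\theta'\phi$. By (11), replacing $\theta'\phi$ by $g$ costs at most $C\sqrt n\gamma^2$. ∎

### A.4 Global equivalence

**Preliminary estimators.** Put $\delta_n=\gamma_n/C_0$ and choose $j$ with $2^{-js}\asymp\delta_n$. Consider the $L^2$ projection onto piecewise polynomials of degree less than $s$ at level $j$. It is bounded in the sup norm uniformly in $j$, so its bias on a bounded subset of $C^s$ is at most $C\delta_n$. Its range has an orthonormal basis of at most $Cn$ functions. These are bounded by $C2^{jk/2}$, and only boundedly many are nonzero at any point.

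From $\mathcal G(w_1)$, estimate the coefficients of $\sqrt f$. Gaussian tail bounds show that all errors are at most $C\sqrt{\log n/n}$, with probability at least $1-C/n$.

From the first half of the chain, use $Z_q,Z_{2q},\dots$. By A.3, their joint law is within $1/n$ in total variation of an i.i.d. sample from $\pi_ff$. The sample size is at least $n/(C\log n)$. Bernstein's inequality shows that all empirical coefficients of $\pi_ff$ have errors at most $C\sqrt{\log^2n/n}$, with probability at least $1-C/n$.

In both cases the estimated function has bounded $C^s$ norm, and the uniform error is at most
$$C\delta_n+C2^{jk/2}\sqrt{\log^2n/n}\le C\delta_n.$$
By (9) and $\pi_f=\int\pi_ff\,dy$, the maps $f\mapsto\sqrt f$ and $f\mapsto\pi_ff$ are bi-Lipschitz on $\mathcal F$ in the sup norm. From a finite $\delta_n$-net of $\mathcal F$, choose the element whose image is closest to the estimate. This gives an estimator $\hat f$ from $\mathcal G(w_1)$ and an estimator $\tilde f$ from the first half of the chain. For $C_0$ large, each is within $\gamma_n$ of $f$ with probability at least $1-C/n$.

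**Proof of Theorem 1(b).** We adapt the sample splitting of Nussbaum (1996). Suppose that, given an earlier observation $\omega$, two continuation experiments are within distance $\delta$ on a parameter set $\Theta_\omega$. Suppose also that $\sup_fP_f(f\notin\Theta_\omega)\le\delta'$. Applying the kernels conditionally on $\omega$ shows that the two combined experiments are within $\delta+\delta'$.

The kernels below can be chosen measurable in $\omega$. The estimators take finitely many values. In A.2, the process $A$ is the gradient of a Gaussian convolution of a bounded Borel function, so it is Borel in the initial state. Stochastic integrals and conditional distributions then have jointly Borel versions.

Let $n_1=\lfloor n/2\rfloor$ and $n_2=n-n_1$. Part (a) applies at both sample sizes, since $\gamma_n\le\gamma_{n_i}$ and $r_{n_i}\le Cr_n$. We make three replacements.

1. Condition on the first half and use $\tilde f$ as the center. By (a), the second half can be replaced by $\mathcal G(n_2\pi_{\tilde f})$ at cost $Cr_n$. Split this experiment into $\mathcal G(w_1)$ and $\mathcal G(w)$, where $w=n_2\pi_{\tilde f}-w_1\ge w_1$. The observation from $\mathcal G(w_1)$ is independent of the first half. Compute $\hat f$ from it.

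2. Condition on the first half and on $\mathcal G(w_1)$. Replace $\mathcal G(w)$ by $\mathcal G(w')$, where $w'=n_2\pi_{\hat f}-w_1$. To do this, subtract $2(w\hat f)^{1/2}$ from the observation and add $2(w'\hat f)^{1/2}$, or conversely. The error in the drift is
$$2\big(\sqrt w-\sqrt{w'}\big)\big(f^{1/2}-\hat f^{1/2}\big).$$
If $f$ is within $\gamma_n$ of both estimators, (9) bounds this by $C\sqrt n\gamma_n^2\le Cr_n$.

3. The first half is now independent of both Gaussian observations. Condition on them and use $\hat f$ as the center. By (a), the first half can be replaced by $\mathcal G(n_1\pi_{\hat f})$ at cost $Cr_n$.

Merging the last experiment with $\mathcal G(w')$ gives $\mathcal G(n\pi_{\hat f}-w_1)$. Together with $\mathcal G(w_1)$, this is $\mathcal G_n$. ∎

### A.5 Failure at and below the threshold

**Proof of Theorem 2.** Like Brown and Zhang (1998), we compare Bayes risks under a prior on many small bumps. Fix a large constant $K$. Divide $[0,1]^k$ into $M=l^k$ equal cubes, where $l=\lceil(Kn)^{1/k}\rceil$. Then $Kn\le M\le2^kKn$. The constants $C$ and $c_1$ below do not depend on $K$.

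Take a nonzero smooth function $u$, supported inside the unit cube, with $|u|\le1$ and $\int u(x,y)\,dy=0$ for every $x$. Let $u_j$ be its copy on cube $j$, with the same height. For $\sigma\in\{-1,1\}^M$ put
$$f_\sigma=1+a\sum_j\sigma_ju_j,\qquad a=a_0M^{-1/2}.$$
Since $s\le k/2$, we have $al^s\le a_0$. So all $f_\sigma$ belong to $\mathcal F$ for a small fixed $a_0\le1/2$.

Give $\sigma$ the uniform prior. An action is a vector $g\in\{-1,0,1\}^M$ with at most $n$ nonzero entries. Its payoff is $\sin(vg'\sigma)$, where $v=n^{-1/2}$.

In both experiments the likelihood factors over the cubes. The signs are therefore independent under the posterior. If $m_j$ are their posterior means, the posterior payoff is
$$\operatorname{Im}\prod_{j:g_j\ne0}(\cos v+ig_jm_j\sin v).\tag{12}$$

*The experiment $\mathcal E_n$.* If cube $j$ contains exactly one point $Z_t$, then $m_j=au_j(Z_t)$. Choose $g_j=\operatorname{sign}m_j$ on these cubes and $g_j=0$ elsewhere. The product in (12) has modulus at least $\cos^nv\ge1/2$. Its argument is
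$$\sum_{g_j\ne0}\arctan(|m_j|\tan v),$$
which lies between $\frac v2\sum_{g_j\ne0}|m_j|$ and $2a\sqrt n\le1$. So (12) is at least $\frac v8\sum_{g_j\ne0}|m_j|$.

The transition densities lie in $[1/2,2]$. For $t>p$ we thus have $\mathrm E\sum_j|u_j(Z_t)|\ge2^{-p-1}\|u\|_1$. Two points $Z_t$ and $Z_{t'}$ share a cube with probability at most $2^{p+1}/M$ if $|t-t'|>p$. If $0<|t-t'|\le p$, the probability is at most $2l^{-d}$, because the later $Y$ must fall in the same cube of $[0,1]^d$ as the earlier one. Hence $Z_t$ shares its cube with some other point with probability at most $2^{p+1}/K+4pl^{-d}$. For large $K$ and $n$, the Bayes payoff in $\mathcal E_n$ is therefore at least $c_1a\sqrt n$, with $c_1>0$.

*The experiment $\mathcal G_n$.* If all $|z_j|\le1$, then $|\operatorname{Im}\prod z_j|\le\sum|\operatorname{Im}z_j|$. By Hölder's inequality, (12) is at most $vn^{3/4}(\sum_jm_j^4)^{1/4}$ for every action.

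Here $m_j=\tanh(\Lambda_j/2)$, where $\Lambda_j$ is the log-likelihood ratio of $\sigma_j=1$ against $\sigma_j=-1$. Each stage contributes to $\Lambda_j$ a term
$$\int\delta\,dW+\tfrac12\sigma_j\|\delta\|_2^2,\qquad\delta=2\sqrt w\,\big(\sqrt{1+au_j}-\sqrt{1-au_j}\big),$$
where the weight $w\le L^pn$ is fixed before that stage is observed. As $\|\delta\|_2^2\le Cna^2/M\le C$, we get $\mathrm Em_j^4\le C(na^2/M)^2$. The Bayes payoff in $\mathcal G_n$ is therefore at most
$$Ca\sqrt n\,(n/M)^{1/4}\le CK^{-1/4}a\sqrt n.$$

Fix $K$ so large that, in addition, $CK^{-1/4}\le c_1/2$. Since $a\sqrt n\ge a_0(2^kK)^{-1/2}$, the two Bayes payoffs differ by at least a positive constant for all large $n$. The payoff lies in $[-1,1]$, so their difference is at most $2\Delta(\mathcal E_n,\mathcal G_n)$. ∎
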